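\documentclass[12pt]{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Heat kernel comparison and gradient estimates]{Heat kernel comparison theorems and the Bakry--\'Emery estimate on sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the pointwise estimate $|\nabla P_tf|\leq CP_t|\nabla f|$ for the heat flow on every Carnot group, on every compact sub-Riemannian manifold, and on every complete Sasakian manifold of non-negative Tanaka--Webster Ricci curvature. This extends the theorem of H.-Q. Li for the Heisenberg group. The main tool is a Bishop type comparison theorem for the heat kernel.
\end{abstract}


\maketitle

\section{Introduction}

The Bakry--\'Emery estimate $|\nabla P_tf|\leq P_t|\nabla f|$ is one of the main ways in which non-negative Ricci curvature enters the analysis of the heat flow. In this paper, we show that it holds, up to a multiplicative constant, on a large class of sub-Riemannian manifolds.

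Recall that a sub-Riemannian structure on a connected manifold $M$ can be given by smooth vector fields $X_1,\dots,X_m$ satisfying the H\"ormander condition. We fix a smooth positive measure $\mu$ and assume that the sub-Riemannian distance $d$ is complete. Let $\nabla f=(X_1f,\dots,X_mf)$ be the horizontal gradient and let $\Delta=-\sum_iX_i^*X_i$ be the sub-Laplacian. The heat semigroup $e^{t\Delta}$ and its kernel are denoted by $P_t$ and $p_t(x,y)$. The estimate in question is
\begin{equation}\label{Li}
|\nabla P_tf|\leq C\,P_t|\nabla f|\qquad\text{for all }t>0.
\end{equation}

On the Heisenberg group, Driver and Melcher \cite{DrMe} proved the weaker estimates $|\nabla P_tf|^q\leq C_qP_t|\nabla f|^q$ for $q>1$, and Melcher \cite{Me} extended them to all Carnot groups. The case $q=1$ is the one which gives the logarithmic Sobolev inequality for the heat kernel measure. It was proved for the Heisenberg group by H.-Q. Li \cite{Li} (see also \cite{BBBC}). It was later obtained for H-type groups \cite{El,HuLi} and for some further groups of step two, including the free one on three generators \cite{MaZh}. These proofs depend on precise information about an explicit heat kernel. To our knowledge, (\ref{Li}) has remained open for general Carnot groups. The following theorem settles this problem.

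\begin{thm}\label{main1}
Let $M$ be a connected Lie group of polynomial volume growth, for instance a Carnot group of any step. Assume that $X_1,\dots,X_m$ are left-invariant and that $\mu$ is a Haar measure. Then there is a constant $C$ such that (\ref{Li}) holds for all bounded smooth functions $f$.
\end{thm}

The estimate also follows from a curvature bound alone. Under the assumption below, the estimates of \cite{BaGa,BaBo} contain the derivative of $f$ along the Reeb field on the right hand side.

\begin{thm}\label{main2}
Let $M$ be a complete Sasakian manifold of dimension $2n+1$ with its natural sub-Riemannian structure and its Riemannian volume. Assume that the Tanaka--Webster Ricci curvature is non-negative on the contact distribution. Then (\ref{Li}) holds for all bounded smooth functions $f$, with a constant $C$ depending only on $n$.
\end{thm}

In the compact case no assumption is needed on the step, on the curvature, or on abnormal geodesics.

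\begin{thm}\label{main3}
Let $M$ be a compact sub-Riemannian manifold without boundary and let $\lambda_1$ be the first positive eigenvalue of $-\Delta$. Then there is a constant $C$ such that
\[
|\nabla P_tf|\leq Ce^{-\lambda_1t}P_t|\nabla f|
\]
for all $t>0$ and all smooth functions $f$.
\end{thm}

All three results come from one general statement. Let $V(x,r)$ be the measure of the ball of radius $r$ centered at $x$.

\begin{thm}\label{main4}
Assume that there are constants $A\geq 1$ and $T\in(0,\infty]$ such that, for all $x,y$ in $M$ and $0<t<T$,
\begin{enumerate}
\item[(H1)] $V(x,2\sqrt t)\leq A\,V(x,\sqrt t)$,
\item[(H2)] $\displaystyle\frac{e^{-Ad(x,y)^2/t}}{A\,V(x,\sqrt t)}\leq p_t(x,y)\leq \frac{A\,e^{-d(x,y)^2/(At)}}{V(x,\sqrt t)}$,
\item[(H3)] $\displaystyle|\nabla_xp_t(x,y)|\leq \frac{A\,e^{-d(x,y)^2/(At)}}{\sqrt t\,V(x,\sqrt t)}$.
\end{enumerate}
Then there is a constant $C$, depending only on $A$, such that
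\[
|\nabla P_tf|\leq C^{1+t/T}P_t|\nabla f|
\]
for all $t>0$ and all bounded smooth functions $f$. Here $t/T=0$ if $T=\infty$.
\end{thm}

The closest earlier result in this generality is due to Coulhon, Jiang, Koskela, and Sikora \cite{CJKS}. Suppose that $M$ is non-compact and that (H1) and (H2) hold with $T=\infty$. They show that (H3) is then equivalent to $\|\nabla P_tf\|_\infty\leq Ct^{-1/2}\|f\|_\infty$, and also to the estimate $|\nabla P_tf|^2\leq CP_{ct}|\nabla f|^2$ for some constants $C$ and $c$. Theorem \ref{main4} removes both the square and the change of time. Since (\ref{Li}) implies their last estimate, it also shows that (H3) is necessary and sufficient for (\ref{Li}) in their setting.

\begin{cor}\label{LSI}
Assume that (H1)--(H3) hold with $T=\infty$, as they do in Theorems \ref{main1} and \ref{main2}, and let $C$ be the constant in (\ref{Li}). Then, for all $t>0$,
\begin{enumerate}
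\item $P_t(f^2\log f^2)-P_t(f^2)\log P_t(f^2)\leq 4C^2t\,P_t(|\nabla f|^2)$ for all $f$ in $C_c^\infty(M)$,
\item the $L^\infty$-Wasserstein distance between the measures $p_t(x,\cdot)\mu$ and $p_t(x',\cdot)\mu$ is at most $Cd(x,x')$.
\end{enumerate}
\end{cor}

Our main tool resembles the Bishop and Laplacian comparison theorems of Lee and C. Li \cite{LeLi}. They compare the logarithmic time derivative of the density of the geodesic flow with that of a model having the same momentum. This one comparison gives a bound for second derivatives of the distance and, after integration in time, a comparison of measures. We prove an analogous comparison for the heat flow. The model is now the Gaussian, whose logarithmic time derivative at distance $d$ is $d^2/4t^2$ to leading order. The comparison takes the following form.

\begin{thm}\label{main5}
Assume that (H1) and (H2) hold. Then there are positive constants $c$, $C$, and $\eps$, depending only on $A$, such that
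\[
c\exp\left(\frac{c\,h\,d(x,y)^2}{t^2}\right)\leq\frac{p_{t+h}(x,y)}{p_t(x,y)}\leq C\exp\left(\frac{C\,h\,d(x,y)^2}{t^2}\right)
\]
for all $x,y$ in $M$ and $0<h\leq t\leq\eps T$.
\end{thm}

Note that (H2) determines $p_t(x,y)$ only up to a factor $e^{Cd^2/t}$, while Theorem \ref{main5} is accurate up to a constant factor over time intervals of length $t^2/d^2$.

The Riccati equation used in \cite{LeLi} cannot serve in our generality. Indeed, the measure contraction property fails on some Carnot groups \cite{BoRi} and on some compact manifolds of step two \cite{RiZh}. Its role is played here by a variation formula along the Brownian bridge, which we average over the whole path.

Here is the plan of the paper. In section \ref{heat}, we fix the notation and collect some consequences of the Gaussian bounds. Theorem \ref{main5} is proved in section \ref{growth}. In section \ref{Hessian}, we deduce a comparison theorem for the mixed Hessian of the heat kernel. In section \ref{Model}, we check (H1)--(H3) for the three classes of examples. Section \ref{gradient} contains the proofs of Theorems \ref{main1} to \ref{main4}. Two standard arguments are left to the appendix.

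\smallskip

\section{Sub-Riemannian manifolds and heat kernels}\label{heat}

In this section, we recall the basic properties of the heat kernel and state the comparisons which follow directly from the Gaussian bounds.

Since $d$ is complete, there are functions $\chi_j$ in $C_c^\infty(M)$ such that $0\leq\chi_j\leq 1$, $\chi_j\to 1$ pointwise, and $\|\nabla\chi_j\|_\infty\to 0$. The operator $\Delta$ is essentially self-adjoint on $C_c^\infty(M)$, and $p_t(x,y)$ is smooth, positive, and symmetric. Under (H1) the volume of balls grows at most exponentially, so $P_t1=1$ (see \cite{St}). If $f$ is smooth and constant outside a compact set, then
\begin{equation}\label{parts}
\frac{\partial}{\partial s}P_sf(x)=P_s\Delta f(x)=-\int_M\left<\nabla_yp_s(x,y),\nabla f(y)\right>d\mu(y).
\end{equation}

From now on, $c$ and $C$ denote positive constants which depend only on $A$ and may change from line to line. We set
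\[
L=2A^2\geq 2.
\]
A time $t>0$ is called \emph{short} if $t\leq\eps T$. The constant $\eps$ depends only on $A$ and will be decreased finitely many times, so that all times appearing in a proof are less than $T$. If $T=\infty$, then every time is short. We write $d$ for $d(x,y)$ when there is no risk of confusion.

The proof of the following lemma is given in the appendix.

\begin{lem}\label{step}
Assume that (H1) and (H2) hold and let $s$ be short. Then
\begin{enumerate}
\item $e^{d^2/(2As)}p_s(x,y)\leq Cp_\sigma(x,y)$ if $Ls\leq\sigma\leq 2Ls$,
\item $p_\sigma(x,y)\leq A^2e^{Ad^2/s}p_s(x,y)$ if $s\leq\sigma<T$,
\item $p_s(x,y)\leq Cp_{Ls}(z,y)$ if $d(x,z)\leq\sqrt s$.
\end{enumerate}
If (H3) also holds, then
\begin{enumerate}
\setcounter{enumi}{3}
\item $|\nabla_xp_s(x,y)|+|\nabla_yp_s(x,y)|\leq Cs^{-1/2}p_{Ls}(x,y)$.
\end{enumerate}
\end{lem}

By (3) and (4), the function $|\nabla_xp_s(x,\cdot)|$ is dominated by an integrable function, locally uniformly in $x$. This justifies the differentiations under the integral sign which are made below.

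\smallskip

\section{Heat kernel growth estimates}\label{growth}

In this section, we prove Theorem \ref{main5}. Cutting a path into short pieces is the classical way to obtain Gaussian lower bounds (see \cite{FaSt}). There, a constant factor is lost on every piece. Here only one piece is changed at a time, so the constant is lost only once.

Fix $x$ and $y$ in $M$, a time $t>0$, and an integer $N\geq 1$. Let $\delta=t/N$, $x_0=x$, and $x_N=y$. By the semigroup property,
\[
d\nu_{t,N}=\frac{1}{p_t(x,y)}\prod_{i=1}^Np_\delta(x_{i-1},x_i)\,d\mu(x_1)\cdots d\mu(x_{N-1})
\]
is a probability measure on $M^{N-1}$. It is the law of the Brownian bridge from $x$ to $y$ observed at the times $i\delta$. Let $d_j=d(x_{j-1},x_j)$.

\begin{lem}\label{variation}
For each $j=1,\dots,N$ and each $h>-\delta$,
\[
\frac{p_{t+h}(x,y)}{p_t(x,y)}=\int\frac{p_{\delta+h}(x_{j-1},x_j)}{p_\delta(x_{j-1},x_j)}\,d\nu_{t,N}.
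\]
\end{lem}

The left hand side does not depend on $j$, so we are free to average over $j$ or to choose it. We also need to know the kinetic energy of the bridge.

\begin{lem}\label{energy}
Assume that (H1) and (H2) hold and let $t$ be short. Then
\begin{enumerate}
\item $\displaystyle\frac1N\sum_{j=1}^N\frac{d_j^2}{\delta}\geq\frac{\delta\,d^2}{t^2}$ at every point of $M^{N-1}$,
\item $\displaystyle\frac1N\sum_{j=1}^N\int\frac{d_j^2}{\delta}\,d\nu_{t,N}\leq C\left(1+\frac{\delta\,d^2}{t^2}\right)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{variation}]
Write $t+h$ as a sum of $N$ times, of which the $j$-th is $\delta+h$ and the others are $\delta$. Apply the semigroup property and divide by $p_t(x,y)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{energy}]
By the triangle inequality and the Cauchy--Schwarz inequality, $d^2\leq N\sum_jd_j^2$. Since $N^2\delta=t^2/\delta$, the first assertion follows.

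For the second one, we apply Lemma \ref{step}(1) with $\sigma=L\delta$ to each of the $N$ factors in $\nu_{t,N}$. The semigroup property and Lemma \ref{step}(2) then give
\[
\int\exp\left(\sum_{j=1}^N\frac{d_j^2}{2A\delta}\right)d\nu_{t,N}\leq C^N\,\frac{p_{Lt}(x,y)}{p_t(x,y)}\leq C^NA^2e^{Ad^2/t}.
\]
By Jensen's inequality,
\[
\frac{1}{2A}\sum_{j=1}^N\int\frac{d_j^2}{\delta}\,d\nu_{t,N}\leq N\log C+2\log A+\frac{Ad^2}{t}.
\]
It remains to divide by $N$ and to note that $1/(Nt)=\delta/t^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main5}]
We begin with the lower bound. Let $N$ be the smallest integer such that $N\geq(L-1)t/h$, and let $\delta=t/N$. Since $h\leq t$, we have $N\leq Lt/h$. Therefore,
\[
(L-1)\delta\leq h\leq L\delta.
\]
In particular, $L\delta\leq\delta+h\leq 2L\delta$. By Lemma \ref{variation} and Lemma \ref{step}(1),
\[
\frac{p_{t+h}(x,y)}{p_t(x,y)}\geq c\int\exp\left(\frac{d_j^2}{2A\delta}\right)d\nu_{t,N}
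\]
for each $j$. We average over $j$ and use the convexity of the exponential function. By Lemma \ref{energy}(1),
\[
\frac{p_{t+h}(x,y)}{p_t(x,y)}\geq c\int\exp\left(\frac{1}{2AN}\sum_{j=1}^N\frac{d_j^2}{\delta}\right)d\nu_{t,N}\geq c\exp\left(\frac{\delta\,d^2}{2At^2}\right).
\]
Since $\delta\geq h/L$, this is the lower bound.

For the upper bound, we shorten one piece of the longer bridge. Let $\tau=t+h$, so that $\tau\geq 2h$. This time, let $N$ be the integer part of $\tau/(2h)$ and let $\delta=\tau/N$. Then
\[
2h\leq\delta\leq 4h.
\]
By Lemma \ref{energy}(2), applied at the time $\tau$, there is an index $j$ such that
\[
\int\frac{d_j^2}{\delta}\,d\nu_{\tau,N}\leq C\left(1+\frac{h\,d^2}{t^2}\right).
\]
We apply Lemma \ref{variation} at the time $\tau$, with this index and with $-h$ in place of $h$. Since $\delta-h\geq\delta/2$, Lemma \ref{step}(2) and Jensen's inequality give
\[
\begin{split}
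\frac{p_t(x,y)}{p_{t+h}(x,y)}&=\int\frac{p_{\delta-h}(x_{j-1},x_j)}{p_\delta(x_{j-1},x_j)}\,d\nu_{\tau,N}\geq\frac{1}{A^2}\int\exp\left(-\frac{2Ad_j^2}{\delta}\right)d\nu_{\tau,N}\\
&\geq\frac{1}{A^2}\exp\left(-2A\int\frac{d_j^2}{\delta}\,d\nu_{\tau,N}\right)\geq c\exp\left(-\frac{C\,h\,d^2}{t^2}\right).
\end{split}
\]
This is the upper bound.
\end{proof}

Applying the lower bound at most $k$ times, we obtain
\begin{equation}\label{mono}
p_s(x,y)\leq C^kp_t(x,y)\qquad\text{if } 2^{-k}t\leq s\leq t \text{ and $t$ is short.}
\end{equation}

\smallskip

\section{Hessian comparison theorem}\label{Hessian}

In this section, we estimate the mixed Hessian of the heat kernel by the heat kernel at the same time. Let $\nabla_x\nabla_yp_t$ be the matrix with entries $X_i^xX_j^yp_t(x,y)$, where the superscript indicates the variable on which the vector field acts. Its Hilbert--Schmidt norm is denoted by $|\nabla_x\nabla_yp_t|$.

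\begin{thm}\label{hess}
Assume that (H1)--(H3) hold and let $t$ be short. Then
\begin{enumerate}
\item $\displaystyle|\nabla_x\nabla_yp_t(x,y)|\leq C\left(\frac1t+\frac{d^2}{t^2}\right)p_t(x,y)$,
\item $\displaystyle\int_t^{2t}|\nabla_x\nabla_yp_s(x,y)|\,ds\leq Cp_{2t}(x,y)$.
\end{enumerate}
\end{thm}

The first assertion uses the upper bound in Theorem \ref{main5}. The second one uses the lower bound, which cancels the unbounded factor $d^2/t^2$.

\begin{proof}
Let
\[
\delta=\frac{t^2}{2L(t+d^2)}\leq\frac t4\qquad\text{and}\qquad h=2(L-1)\delta.
\]
We keep these numbers fixed while differentiating the identity
\[
p_t(x,y)=\int_M\int_Mp_\delta(x,z)\,p_{t-2\delta}(z,w)\,p_\delta(w,y)\,d\mu(z)d\mu(w).
\]
The derivative in $x$ falls on the first factor and the derivative in $y$ on the last. By Lemma \ref{step}(4),
\[
\begin{split}
|\nabla_x\nabla_yp_t(x,y)|&\leq\frac C\delta\int_M\int_Mp_{L\delta}(x,z)\,p_{t-2\delta}(z,w)\,p_{L\delta}(w,y)\,d\mu(z)d\mu(w)\\
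&=\frac C\delta\,p_{t+h}(x,y).
\end{split}
\]
Since $h\leq t$ and $hd^2\leq t^2$, Theorem \ref{main5} gives $p_{t+h}(x,y)\leq Cp_t(x,y)$. This proves the first assertion.

Next, let $t\leq s\leq 2t$. Since $2t-s\leq s$, the lower bound in Theorem \ref{main5} gives
\[
p_s(x,y)\leq C\exp\left(-\frac{c(2t-s)d^2}{t^2}\right)p_{2t}(x,y).
\]
Together with the first assertion, this shows that the integral in (2) is at most
\[
Cp_{2t}(x,y)\int_t^{2t}\left(\frac1t+\frac{d^2}{t^2}\right)\exp\left(-\frac{c(2t-s)d^2}{t^2}\right)ds.
\]
The last integral is at most $1+1/c$.
\end{proof}

\smallskip

\section{Model cases}\label{Model}

In this section, we check that (H1)--(H3) hold in the settings of Theorems \ref{main1}, \ref{main2}, and \ref{main3}. All of this is known or follows quickly from known results.

The first case is that of a connected Lie group of polynomial volume growth with left-invariant H\"ormander vector fields. Here (H1), (H2), and (H3) hold with $T=\infty$. These are theorems of Varopoulos and Saloff-Coste; see \cite{Sa} and \cite[Chapter VIII]{VSC}. The nilpotent case, which contains the Carnot groups, is treated in \cite[Chapter IV]{VSC}.

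The second case is that of a compact manifold. Here (H1) holds with $T=1$ by the theorem of Nagel, Stein, and Wainger \cite{NSW}. The bounds (H2) and (H3) hold with $T=1$ by the theorem of Jerison and S\'anchez-Calle \cite{JeSa}.

The third case is that of a Sasakian manifold. The assumption on the Ricci curvature is weaker than the curvature assumptions of \cite{LeLi} with lower bound zero, since it is the sum of the two conditions imposed there.

\begin{lem}\label{Sasaki}
Under the assumptions of Theorem \ref{main2}, the conditions (H1)--(H3) hold with $T=\infty$ and with a constant $A$ depending only on $n$.
\end{lem}

\begin{proof}
By \cite{BaGa}, the sub-Laplacian satisfies the generalized curvature-dimension inequality with curvature parameter zero, and the other parameters depend only on $n$. We use two consequences of this inequality. First, (H1) and (H2) hold with $T=\infty$ and $A=A(n)$ by \cite{BBG}. Second, by the reverse Poincar\'e inequality of \cite{BaBo},
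\[
t\,|\nabla P_tf|^2\leq C(n)\,P_t(f^2)
\]
for all bounded functions $f$.

We apply the latter to $f=p_t(\cdot,y)$ and obtain
\[
t\,|\nabla_xp_{2t}(x,y)|^2\leq C\int_Mp_t(x,z)\,p_t(z,y)^2\,d\mu(z).
\]
By Lemma \ref{step}(1) and (H2), the integrand is at most
\[
\frac{C\,p_{Lt}(x,z)}{V(y,\sqrt t)^2}\exp\left(-\frac{d(x,z)^2+d(z,y)^2}{2At}\right)\leq\frac{C\,p_{Lt}(x,z)}{V(y,\sqrt t)^2}\,e^{-d^2/(4At)}.
\]
Therefore,
\[
|\nabla_xp_{2t}(x,y)|\leq \frac{C\,e^{-d^2/(8At)}}{\sqrt t\,V(y,\sqrt t)}.
\]
Finally, (H1) gives $V(x,\sqrt{2t})\leq C(1+d/\sqrt t)^CV(y,\sqrt t)$. The polynomial factor is absorbed by the Gaussian one, so (H3) holds after increasing $A$.
\end{proof}

\smallskip

\section{Gradient estimates}\label{gradient}

In this section, we prove Theorems \ref{main1} to \ref{main4}. We assume (H1)--(H3) in the next two lemmas. Let $k$ be the smallest integer such that $2^k\geq L+L^3$, and let $\Lambda=2^k$.

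The first lemma is the desired estimate with a longer time on the right hand side. It is an $L^1$ version of the estimate of \cite{CJKS} quoted in the introduction. Its proof adapts Ledoux's argument for Buser's inequality \cite{Le}.

\begin{lem}\label{loss}
If $t$ is short and $f$ is in $C_c^\infty(M)$, then
\[
|\nabla P_tf|\leq CP_{\Lambda t}|\nabla f|.
\]
\end{lem}

The second lemma allows us to make up for the lost time.

\begin{lem}\label{double}
If $t$ is short and $f$ is in $C_c^\infty(M)$, then
\[
|\nabla P_{2t}f-\nabla P_tf|\leq CP_{2t}|\nabla f|.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{loss}]
Fix $x$ in $M$ and let $s=Lt$. We first consider a smooth function $g:M\to[0,1]$ which is constant outside a compact set. Let
\[
v=P_sg(x)\qquad\text{and}\qquad w=P_{Ls}g.
\]
Since $\nabla P_tg=-\nabla P_t(1-g)$, we can apply Lemma \ref{step}(4) to both $g$ and $1-g$. This gives
\begin{equation}\label{loss1}
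\sqrt t\,|\nabla P_tg|(x)\leq C\min\{v,1-v\}\leq 2Cv(1-v).
\end{equation}

If $d(x,z)\leq\sqrt s$, then $v\leq Cw(z)$ and $1-v\leq C(1-w(z))$ by Lemma \ref{step}(3). By (H2), the measure $p_s(x,\cdot)\mu$ gives mass at least $A^{-1}e^{-A}$ to the set of such points $z$. The function $r\mapsto r(1-r)$ is $1$-Lipschitz on $[0,1]$. Therefore,
\begin{equation}\label{loss2}
\begin{split}
v(1-v)&\leq CP_s\big(w(1-w)\big)(x)\\
&\leq CP_s\big(g(1-g)\big)(x)+CP_s|w-g|(x).
\end{split}
\end{equation}

By (\ref{parts}) and Lemma \ref{step}(4),
\[
|w-g|\leq C\int_0^{Ls}r^{-1/2}P_{Lr}|\nabla g|\,dr.
\]
For $0\leq r\leq Ls$, we have $t\leq s+Lr\leq\Lambda t$. Hence, by (\ref{mono}),
\begin{equation}\label{loss3}
P_s|w-g|\leq C\int_0^{Ls}r^{-1/2}P_{s+Lr}|\nabla g|\,dr\leq C\sqrt t\,P_{\Lambda t}|\nabla g|.
\end{equation}
It follows from (\ref{loss1}), (\ref{loss2}), and (\ref{loss3}) that
\begin{equation}\label{loss4}
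|\nabla P_tg|(x)\leq Ct^{-1/2}P_s\big(g(1-g)\big)(x)+CP_{\Lambda t}|\nabla g|(x).
\end{equation}

Now let $f$ be in $C_c^\infty(M)$. Choose a smooth non-decreasing function $\psi$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $\eta>0$ and $a$ in $\Real$, let $g_a=\psi((f-a)/\eta)$. Each $g_a$ is constant outside the support of $f$, and
\[
\int_\Real\big(g_a-\psi(-a/\eta)\big)\,da=f,\qquad\int_\Real|\nabla g_a|\,da=|\nabla f|.
\]
Moreover, $\int_\Real g_a(1-g_a)\,da\leq\eta$ at every point. Applying (\ref{loss4}) to $g_a$ and integrating in $a$, we obtain
\[
|\nabla P_tf|(x)\leq\int_\Real|\nabla P_tg_a|(x)\,da\leq Ct^{-1/2}\eta+CP_{\Lambda t}|\nabla f|(x).
\]
The lemma follows by letting $\eta$ go to zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{double}]
We integrate (\ref{parts}) over $t\leq s\leq 2t$ and differentiate in $x$. Since $f$ has compact support,
\[
|\nabla P_{2t}f-\nabla P_tf|(x)\leq\int_M\left(\int_t^{2t}|\nabla_x\nabla_yp_s(x,y)|\,ds\right)|\nabla f|(y)\,d\mu(y).
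\]
By Theorem \ref{hess}(2), the inner integral is at most $Cp_{2t}(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Assume first that $t$ is short and that $f$ is in $C_c^\infty(M)$. We apply Lemma \ref{loss} at the time $t/\Lambda$ and Lemma \ref{double} at the times $t/2,\dots,t/2^k$. By (\ref{mono}), this gives
\[
|\nabla P_tf|\leq|\nabla P_{t/\Lambda}f|+C\sum_{i=0}^{k-1}P_{t/2^i}|\nabla f|\leq CP_t|\nabla f|.
\]

If $f$ is only bounded and smooth, we apply this estimate to $\chi_jf$. By Lemma \ref{step}(4) and dominated convergence, $\nabla P_t(\chi_jf)\to\nabla P_tf$ pointwise. On the other hand,
\[
P_t|\nabla(\chi_jf)|\leq P_t|\nabla f|+\|f\|_\infty\|\nabla\chi_j\|_\infty.
\]
So the estimate holds for $f$ as well. This finishes the proof if $T=\infty$.

If $T$ is finite, we write an arbitrary time $t$ as a sum of $\ell$ short times, where $\ell\leq 1+t/(\eps T)$. The semigroup preserves positivity, and it maps bounded smooth functions to bounded smooth functions. Applying the estimate $\ell$ times, we obtain $|\nabla P_tf|\leq C^\ell P_t|\nabla f|$. The result follows after increasing $C$.
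\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
By section \ref{Model}, the assumptions of Theorem \ref{main4} hold with $T=\infty$ in both cases. In the Sasakian case, $A$ depends only on $n$, and hence so does $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
In this proof, the constants may depend on the sub-Riemannian structure and on $\mu$. For $t\leq 1$, the result follows from section \ref{Model} and Theorem \ref{main4}.

Let $s\geq 1$ and write $P_s=P_{1/4}P_{s-1/2}P_{1/4}$. The functions $X_i^xp_{1/4}(x,\cdot)$ have mean zero and are bounded in $L^2(\mu)$, uniformly in $x$. By the spectral theorem,
\[
|\nabla_xp_s(x,y)|+|\nabla_x\nabla_yp_s(x,y)|\leq Ce^{-\lambda_1s}.
\]
In particular, $\nabla P_sf\to 0$ as $s\to\infty$. For $t\geq 1$, it follows from (\ref{parts}) that
\[
\begin{split}
|\nabla P_tf|(x)&\leq\int_t^\infty\int_M|\nabla_x\nabla_yp_s(x,y)|\,|\nabla f|(y)\,d\mu(y)ds\\
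&\leq Ce^{-\lambda_1t}\int_M|\nabla f|\,d\mu.
\end{split}
\]
Since $p_t\geq\min p_1>0$ for $t\geq 1$, the last integral is at most $CP_t|\nabla f|(x)$.
\end{proof}

\smallskip

\section{Appendix}

In this section, we include the two standard arguments which were postponed.

\begin{proof}[Proof of Lemma \ref{step}]
Let $Ls\leq\sigma\leq 2Ls$. By (H1), $V(x,\sqrt\sigma)\leq CV(x,\sqrt s)$. Since $A/\sigma\leq 1/(2As)$, the lower bound in (H2) gives
\[
p_\sigma(x,y)\geq\frac{c\,e^{-d^2/(2As)}}{V(x,\sqrt s)}.
\]
Comparing this with the upper bound in (H2), we obtain (1). Comparing it with (H3) and using the symmetry of the heat kernel, we obtain (4).

If $s\leq\sigma<T$, then
\[
p_\sigma(x,y)\leq\frac{A}{V(x,\sqrt\sigma)}\leq\frac{A}{V(x,\sqrt s)}\leq A^2e^{Ad^2/s}p_s(x,y),
\]
which is (2).

Finally, let $d(x,z)\leq\sqrt s$. Then $d(z,y)^2\leq 2d^2+2s$ and
\[
V(z,\sqrt{Ls})\leq V(x,2\sqrt{Ls})\leq CV(x,\sqrt s).
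\]
It follows from (H2) that
\[
p_{Ls}(z,y)\geq\frac{c\,e^{-d^2/(As)}}{V(x,\sqrt s)}\geq c\,p_s(x,y),
\]
which is (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{LSI}]
For the first assertion, we use the semigroup argument of Bakry and \'Emery as in \cite{BBBC}. Let $g=f^2+\eta$, where $\eta>0$. Differentiating $P_s(P_{t-s}g\log P_{t-s}g)$ in $s$ gives
\[
P_t(g\log g)-P_tg\log P_tg=\int_0^tP_s\left(\frac{|\nabla P_{t-s}g|^2}{P_{t-s}g}\right)ds.
\]
By (\ref{Li}) and the Cauchy--Schwarz inequality,
\[
\frac{|\nabla P_{t-s}g|^2}{P_{t-s}g}\leq C^2P_{t-s}\left(\frac{|\nabla g|^2}{g}\right)\leq 4C^2P_{t-s}(|\nabla f|^2).
\]
The first assertion follows by letting $\eta$ go to zero.

By cutting off and using Friedrichs mollifiers, (\ref{Li}) extends to bounded Lipschitz functions. For such a function, $|\nabla f|$ is almost everywhere at most the local Lipschitz constant of $f$. Kuwada's duality theorem \cite{Ku} states that the resulting $L^1$ gradient estimate is equivalent to the $L^\infty$-Wasserstein estimate with the same constant. This is the second assertion.
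\end{proof}

\end{document}
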